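\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OD}{\mathcal{O}_D}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BP}{\mathrm{BP}}
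\newcommand{\ku}{\mathrm{ku}}
\newcommand{\MString}{\mathrm{MString}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Pt}{\mathrm{Pt}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\cov}[1]{\langle #1\rangle}

\begin{document}

\title{Splitting the String Orientation at Height Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the string orientation $\MString\to\tmf$ has a section after
$K(2)$-localization, at every prime. This is the height two part of the
conjectured Anderson--Brown--Peterson splitting of $\tmf$ from string bordism.
The section lifts to $\MO\cov{m}$ for every $m\geq 8$, and all of these bordism
theories are $K(2)$-locally retracts of $\tmf$-modules. Both results follow
from a criterion, valid at every height, for splitting higher real $K$-theories
off a $K(n)$-local $\EE_\infty$-ring. We verify the criterion by expanding
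cubical structures as in the sharp construction of Ando--French--Ganter and
Carmeli--Luecke.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Let $f\colon M\to R$ be an orientation of a ring spectrum by a Thom spectrum.
A basic question about $f$ is whether it has a section. If it does, then every
$R$-homology class is represented by a manifold, and $R$ is one of the pieces
from which the bordism theory is assembled. Sections exist for $\MO\to\F_2$,
for $\MU_{(p)}\to\BP$, and, by the theorem of Anderson--Brown--Peterson
\cite{abp}, for $\mathrm{MSpin}\to\mathrm{ko}$ at the prime $2$. It has long
been conjectured that the Ando--Hopkins--Rezk orientation \cite{ahr}
\[
\sigma\colon\MString\to\tmf
\]
also has a section at $2$. Devalapurkar proved that $\sigma$ is surjective on
homotopy groups \cite{devsurj}, and deduced a splitting from further
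conjectures \cite{devthom}.

One can pose the problem one height at a time. At height one, string bordism is
understood through spin bordism (cf.\ \cite{hovey}, \cite{laures}), and above
height two $\tmf$ vanishes. At height two and the prime $2$, Laures--Schuster
\cite{ls} split $\MString$ into Morava $E$-theories after tensoring with an
auxiliary Thom spectrum. Tokic \cite{tokic} found a unital section of $\sigma$
after base change to a finite Galois extension of the $K(2)$-local sphere. To
our knowledge these are the closest earlier results. Our first theorem gives
the section with no base change.

\begin{introthm}[\ref{thm_split}]\label{A}
At every prime, the map
\[
L_{K(2)}\MString\to L_{K(2)}\tmf
\]
has a section. So do its composites with the maps from $L_{K(2)}\MO\cov{m}$ for
$m\geq 8$ and from $L_{K(2)}\MU\cov{2k}$ for $k\geq 3$.
\end{introthm}

The work of Anderson--Brown--Peterson also shows that spin bordism is detected
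by characteristic numbers. Our second theorem is a statement of this kind, and
it has a form at every height. Write $E$ for Morava $E$-theory of height $n$,
and $G=\OD^\times\rtimes\mathrm{Gal}$ for the extended Morava stabilizer group.

\begin{introthm}[\ref{thm_retract}]\label{B}
The characteristic number map
\[
L_{K(2)}\MString\to L_{K(2)}(\tmf\wedge\mathrm{BString}_+)
\]
is split injective. More generally, let $M$ be $\MO\cov{m}$ or $\MU\cov{2k}$
with $m,k\geq 1$. Then $M\to\tmf\wedge M$ is $K(2)$-locally split injective. At
any height $n\geq1$, if $H\subset G$ is a finite subgroup containing a finite
$p$-subgroup of $\OD^\times$ of maximal order, then $M\to E^{hH}\wedge M$ is
$K(n)$-locally split injective.
\end{introthm}

Theorem \ref{A} says that raising the connectivity of a bordism theory reveals
nothing about the $K(2)$-local sphere that $\tmf$ does not already see. It also
has a consequence for unlocalized bordism groups.

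\begin{introcor}[\ref{cor_hurewicz}, \ref{cor_manifolds}]\label{C}
For every $m\geq 8$, the unit maps from $\pi_*L_{K(2)}\Sph$ to
$\pi_*L_{K(2)}\MO\cov{m}$ and to $\pi_*L_{K(2)}\tmf$ have the same kernel. If
$X$ is a finite $p$-local spectrum of type $2$, then $\MString_d(X)\to\tmf_d(X)$
is surjective for all sufficiently large $d$.
\end{introcor}

We do not settle the unlocalized conjecture at $2$. At an odd prime there is no
unlocalized section, since the mod $p$ cohomology of $\MString$ is even and
that of $\tmf$ is not.

Our starting point is the sharp construction, introduced by Ando--French--Ganter
\cite{afg} and made $\EE_\infty$ by Carmeli--Luecke \cite{cl}. Applied $k-1$
times, it turns an $\MU\cov{2k}$-orientation into a complex orientation of an
iterated Tate construction. A formal group with a coordinate has no
automorphisms, so one expects a formal group with an $\MU\cov{2k}$-orientation
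to have very few. Let us call a $K(n)$-local $\EE_\infty$-ring \emph{almost
free} if its Morava $K$-homology is even and an open subgroup of $G$ acts freely
on the geometric points of that homology ring (cf.\ Definition
\ref{defn_almost_free}). Our last main result is that this condition reduces
splitting problems to algebra.

\begin{introthm}[\ref{thm_section}, \ref{thm_unital}]\label{D}
Let $M$ be an almost free $K(n)$-local $\EE_\infty$-ring, and let
$R=E^{hH_1}\times\dots\times E^{hH_r}$ for finite subgroups $H_i\subset G$.
\begin{enumerate}
\item A homotopy ring map $M\to R$ has a section if and only if it is surjective
on $K(n)$-homology.
\item There is a unital map $R\to M$ if and only if, for each geometric point of
$M$, a Sylow $p$-subgroup of its stabilizer is conjugate into some $H_i$.
\end{enumerate}
\end{introthm}

The idea of the proof is as follows. The ring $R$ is a colimit of self-dual
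finite \'etale algebras $R_j$ over the $K(n)$-local sphere. So to give a map
$R\to M$ it is enough to give classes in $\pi_0(R_j\otimes M)$ which are
compatible under transfer. Multiplicative norms supply enough classes to
determine where the transfer ideals vanish, with no need to know any
differential. This is the use we make of the $\EE_\infty$-structure. The
rigidity of finite subgroups of $G$ then forces the transfer ideals to
stabilize. The model for such results is the splitting of $L_{K(n)}\BP$ by
Hovey--Sadofsky \cite{hsad}, where all stabilizers are trivial.

\subsection{Conventions}

\begin{itemize}
\item We fix a prime $p$ and a height $n\geq 1$. Except in Corollary
\ref{cor_manifolds}, all spectra, colimits and tensor products $\otimes$ are
$K(n)$-localized. Whenever $\tmf$ appears, $n=2$. The symbol $\wedge$ is the
unlocalized smash product.
\item Sections are maps of spectra. A \emph{unital map} between ring spectra is a
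map of spectra which preserves the unit up to homotopy.
\item $\MU\cov{m}$ and $\MO\cov{m}$ are the Thom spectra over the
$(m-1)$-connected covers of $\BU$ and $\mathrm{BO}$. Thus
$\MString=\MO\cov{8}=\MO\cov{6}$, and there are compatible ring maps
$\MU\cov{2k}\to\MO\cov{m}$ for $2k\geq m$.
\item $L$ is an algebraically closed field of characteristic $p$, large enough to
contain the residue fields of all the $\F_p$-algebras under discussion.
\end{itemize}

\section{Recollection of Morava $E$-theory and its Galois extensions}

Nothing in this section is new. We use it to state the results that we quote.

\subsection{Geometric points}\label{sec_points}

Let $\Gamma$ be the Honda formal group law of height $n$ over $\kappa=\F_{p^n}$.
Its endomorphism ring $\OD$ is the maximal order in a central division algebra
$D$ of degree $n$ over $\Q_p$. We put
\[
G=\OD^\times\rtimes\mathrm{Gal}(\kappa/\F_p),\qquad N_j=1+p^j\OD\quad(j\geq1).
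\]
The $N_j$ are open normal pro-$p$ subgroups of $G$. They form a neighborhood
basis of the identity, and are torsion free for $j\geq 2$. Let $E$ be the Morava
$E$-theory of $\Gamma$, and $\m\subset E_0$ the maximal ideal. We write
$E_*M=\pi_*(E\otimes M)$.

Suppose that $K(n)_*M$ is even. Then $E_*M$ is the $\m$-adic completion of a
free $E_*$-module on even generators \cite[Proposition 8.4]{hs}, and
\[
K_0M:=E_0M/\m
\]
is a two-periodic form of $K(n)_*M$. It is a discrete $G$-module. In this
situation there is a convergent descent spectral sequence (\cite{dh}, \cite{bh})
\begin{equation}\label{eq_descent}
H^s_c(G;E_tM)\Longrightarrow\pi_{t-s}M.
\end{equation}

\begin{defn}\label{defn_almost_free}
Let $M$ be an $\EE_\infty$-ring with $K(n)_*M$ even. A \emph{geometric point} of
$M$ is a ring map $\xi\colon K_0M\to L$. These form a $G$-set $\Pt(M)$, and we
write $G_\xi$ for the stabilizer of $\xi$. We say that $M$ is \emph{almost free}
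if some $N_j$ acts freely on $\Pt(M)$.
\end{defn}

Note that $G_\xi\subset\OD^\times$, since $\xi$ is injective on $\kappa$. If $M$
is almost free then every $G_\xi$ is finite. We will need the following form of
a classical fact of invariant theory.

\begin{lem}\label{lem_noether}
Let a profinite group $U$ act continuously on a discrete commutative ring $A$,
and let $\Lambda\subset A^U$ be a subring. Suppose that for all
$r_1,\dots,r_m\in A$ there is an open normal subgroup $N\subset U$ fixing the
$r_i$, such that the polynomial
\begin{equation}\label{eq_poly}
\prod_{g\in U/N}\bigl(z_0+z_1\,g(r_1)+\dots+z_m\,g(r_m)\bigr)
\end{equation}
has coefficients in $\Lambda$. Then $A$ is integral over $\Lambda$, and two ring
maps $A\to L$ which agree on $\Lambda$ lie in the same $U$-orbit. This applies
in particular to $\Lambda=A^U$.
\end{lem}

\begin{proof}
Taking $m=1$ and $z_1=-1$ gives integrality. If $\xi$ and $\xi'$ agree on
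$\Lambda$, then unique factorization in $L[z_0,\dots,z_m]$ provides $g\in U$
with $\xi'(r_i)=\xi(gr_i)$ for all $i$. By compactness, one $g$ works for all
elements of $A$.
\end{proof}

\subsection{Finite Galois extensions and transfers}\label{sec_galois}

Devinatz--Hopkins \cite{dh} attach an $\EE_\infty$-ring $E^{hU}$ to each closed
subgroup $U\subset G$. For $N$ open and normal, $\Sph\to E^{hN}$ is a faithful
Galois extension with group $Q=G/N$ (\cite[\S5.4]{rognes}, \cite{mathewgal}). By
Galois descent, $Y\mapsto(E^{hN}\otimes Y)^{hQ}$ is a symmetric monoidal functor
on finite spectra with $Q$-action. For a finite $Q$-set $T$, we write $E(T)$ for
its value on the permutation object $\Sph^T$, and we put
\[
M(T)=M\otimes E(T).
\]
This does not depend on $N$. For $N\subset U$ we have $E(G/U)=E^{hU}$ and
$M(G/U)=M(G/N)^{h(U/N)}$. The following properties are inherited from
permutation objects.
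\begin{enumerate}
\item There is a $G$-equivariant isomorphism $E_*M(T)=\Map(T,E_*M)$. So when
$K(n)_*M$ is even, a class $a\in\pi_0M(T)$ gives an equivariant function
$\bar a\colon T\to K_0M$.
\item A map $q\colon T'\to T$ induces a ring map $q^*\colon E(T)\to E(T')$ and an
$E(T)$-linear transfer $q_!\colon E(T')\to E(T)$, both functorially. On
$E$-homology the transfer sums over the fibers of $q$.
\item $E(T)$ is self-dual, and $q_!$ is dual to $q^*$. So a class
$a\in\pi_0M(T)$ is the same as a homotopy class of maps $E(T)\to M$. On $K_0$
this map sends $h\in\Map(T,\kappa)$ to $\sum_t h(t)\bar a(t)$.
\end{enumerate}

Now let $\Omega=G/H_1\sqcup\dots\sqcup G/H_r$ with each $H_i$ finite, and put
$\Omega_j=N_j\backslash\Omega$. By \cite{dh},
\begin{equation}\label{eq_colim}
E(\Omega):=\operatorname*{colim}_j E(\Omega_j)\simeq
E^{hH_1}\times\dots\times E^{hH_r},
\end{equation}
and $K_0E(\Omega)$ is the ring $C(\Omega,\kappa)$ of continuous functions. The
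letter $\Omega$ always denotes a $G$-set of this form.

\subsection{Finite subgroups}

The first lemma is the usual rigidity of finite groups, proved by averaging.

\begin{lem}\label{lem_rigid}
Let $H\subset G$ be finite, let $c\geq v_p(|H|)$, and let $j\geq2$. If
$F\subset N_{j+c}H$ is a finite subgroup, then $bFb^{-1}\subset H$ for some
$b\in N_j$.
\end{lem}

\begin{proof}
Since $N_{j+c}$ is torsion free, projection to $N_{j+c}H/N_{j+c}=H$ is an
injective homomorphism $\rho\colon F\to H$. Each $d_f=\rho(f)f^{-1}$ lies in
$N_{j+c}$, and hence
\[
b=\frac1{|F|}\sum_{f\in F}d_f\in 1+p^j\OD.
\]
Conjugation by $g\in G$ extends to a ring automorphism of $D$. For $g\in F$ we
may therefore average the identity $d_{gf}=d_g\cdot gd_fg^{-1}$ over $f$. We get
$b=d_g\cdot gbg^{-1}$, that is, $bgb^{-1}=\rho(g)$.
\end{proof}

The second is part of the classification of finite subgroups (\cite{hewett},
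\cite{bujard}).

\begin{lem}\label{lem_sylow}
Let $P_0$ be a finite $p$-subgroup of $\OD^\times$ of maximal order. Every finite
$p$-subgroup $P\subset\OD^\times$ is conjugate in $\OD^\times$ to a subgroup of
$P_0$. When $n=2$, the group $P_0$ is $Q_8$ for $p=2$, is $C_3$ for $p=3$, and
is trivial otherwise.
\end{lem}

\begin{proof}
A finite $p$-subgroup of a division algebra is cyclic or generalized quaternion,
and $D^\times$ has an element of order $p^r>1$ exactly when $p^{r-1}(p-1)$
divides $n$. Suppose that $D^\times$ contains no $Q_8$. Then $P$ and $P_0$ are
cyclic. The field $\Q_p(P_0)$ is totally ramified, so its centralizer contains a
uniformizer of $D$. Suppose instead that $p=2$ and $D^\times$ contains $Q_8$.
Then $D=D_2\otimes D'$, where $D_2$ is the quaternion algebra spanned by $Q_8$
and $D'$ has odd degree. So there is no element of order $8$, and $P_0\cong Q_8$.
We may assume that $P_0$ spans $D_2$. Its normalizer contains $1+i$ and
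$D'^\times$, and hence again a uniformizer of $D$.

In both cases $P$ embeds abstractly in $P_0$, so by the Skolem--Noether theorem
some element of $D^\times$ conjugates $P$ into $P_0$. Multiplying by a power of
a uniformizer which normalizes $P_0$ makes this element a unit. (For odd $p$
only the cyclic case occurs.)
\end{proof}

\subsection{Topological modular forms}\label{sec_tmf}

Let $n=2$. We use two standard facts (cf.\ \cite{behrens}).
\begin{enumerate}
\item[(T1)] As $K(2)$-local ring spectra,
$\tmf\simeq\TMF\simeq E(\Omega_{\mathrm{ell}})$ for a $G$-set
$\Omega_{\mathrm{ell}}$ of the above form. The stabilizers of its points in
$\OD^\times$ are the automorphism groups of the supersingular elliptic curves
over $\overline{\F}_p$.
\item[(T2)] $\Pt(\tmf)$ is the set of isomorphism classes of triples
$(\iota,C,\varphi)$, where $\iota\colon\kappa\to L$ is an embedding, $C$ is an
elliptic curve over $L$, and $\varphi\colon\iota_*\Gamma\simeq\widehat C$.
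\end{enumerate}
The supersingular curve in characteristic $2$ has $24$ automorphisms, and the
one in characteristic $3$ has $12$. So by Lemma \ref{lem_sylow}, every finite
$p$-subgroup of $\OD^\times$ fixes a point of $\Omega_{\mathrm{ell}}$.

\section{Transfer ideals}

Throughout this section and the next, $M$ is an almost free $\EE_\infty$-ring
and $A=K_0M$. For a finite $G$-set $T$, we regard $a\in\pi_0M(T)$ as a
$G$-invariant function on $\Pt(M)\times T$ by the formula
\[
a(\xi,t)=\xi(\bar a(t))\in L.
\]
Evaluation at $(\xi,t)$ is a ring map. Our first goal is to show that there are
many such functions.

\subsection{Producing homotopy classes}

\begin{prop}\label{prop_free}
If $N=N_j$ acts freely on $\Pt(M)$, then evaluation at the identity coset is a
surjection $\pi_0M(G/N)\to A^N$.
\end{prop}

\begin{proof}
Let $N'\subset N$ be open and normal. By Lemma \ref{lem_noether}, the set of
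ring maps $A^{N'}\to L$ is $N'\backslash\Pt(M)$, on which $N/N'$ acts freely.
Hence $A^N\to A^{N'}$ is a Galois extension of rings, and so has surjective trace
\cite[Theorem 1.3, Lemma 1.6]{chr}. It follows that $H^s(N/N';A^{N'})=0$ for
$s>0$. Passing to the colimit, $H^s_c(N;A)=0$ for $s>0$.

The $\m$-adic filtration of $E_tM$ has layers
$(\m^iE_t/\m^{i+1}E_t)\otimes_\kappa A$. The first factor is a
finite-dimensional $\kappa$-linear representation of the pro-$p$ group $N$, so
each layer is a finite iterated extension of copies of $A$. Therefore the
modules $E_tM/\m^i$ have no higher cohomology, and their invariants form a tower
of surjections. In the limit, $H_c^s(N;E_tM)=0$ for $s>0$, and
$(E_0M)^N\to A^N$ is onto. By Shapiro's lemma, the spectral sequence
\eqref{eq_descent} for $M(G/N)$ has $E_2$-page $H^*_c(N;E_*M)$. Thus
$\pi_0M(G/N)=(E_0M)^N$.
\end{proof}

\begin{prop}\label{prop_enough}
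Let $T$ be any finite $G$-set.
\begin{enumerate}
\item The elements of $\pi_0M(T)$ separate the $G$-orbits of $\Pt(M)\times T$.
\item An ideal of $\pi_0M(T)$ which vanishes at no point of $\Pt(M)\times T$ is
the unit ideal.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $T=G/U$. The orbits in question are then the $U$-orbits of
$\Pt(M)$. Let $\Lambda\subset A^U$ be the image of $\pi_0M(T)$. We claim that
$\Lambda$ satisfies the hypothesis of Lemma \ref{lem_noether}.

Given $r_1,\dots,r_m\in A$, choose $N=N_j\subset U$ which fixes them and acts
freely on $\Pt(M)$. Put $Q=U/N$ and $B=M(G/N)$. This is an $\EE_\infty$-ring with
$Q$-action, and $B^{hQ}=M(T)$. By Proposition \ref{prop_free} we can lift $r_i$
to $b_i\in\pi_0B$. Put $b_0=1$. For each subgroup $V\subset Q$ there are maps
\[
\mathrm{Nm}^V\colon\pi_0B\to\pi_0B^{hV},\qquad
\mathrm{tr}_V^Q\colon\pi_0B^{hV}\to\pi_0B^{hQ},
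\]
which refine the product over $V$ and the sum over $Q/V$. The first is the
multiplicative norm, which goes back to Evens \cite{evens}. It sends
$b\colon\Sph\to B$ to the $V$-equivariant composite
$\Sph=\Sph^{\otimes V}\to B^{\otimes V}\to B$.

The terms in the expansion of \eqref{eq_poly} are indexed by the functions
$e\colon Q\to\{0,\dots,m\}$, which $Q$ permutes by left translation. If $e$ has
stabilizer $V$, then the orbit of $e$ contributes a monomial in the $z_i$ times
the image in $A$ of
\[
\mathrm{tr}_V^Q\,\mathrm{Nm}^V\Bigl(\prod_{g}g\,b_{e(g)}\Bigr)\in\pi_0M(T),
\]
where $g$ runs over representatives for $V\backslash Q$. This proves the claim,
and with it (1).

For (2), note that $A$ is integral over $\Lambda$, so every maximal ideal of
$\Lambda$ is killed by a geometric point. Thus an ideal which vanishes nowhere
contains an element $a$ with $\bar a=1$. Since $E_0M(T)$ is $\m$-complete, $a$ is
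a unit there. Multiplication by $a$ on $M(T)$ is then an $E$-equivalence, and
hence an equivalence.
\end{proof}

\subsection{The zeros of a transfer}

For a map $q\colon T'\to T$ of finite $G$-sets, define the \emph{transfer ideal}
\[
I(T'/T)=\mathrm{im}\bigl(q_!\colon\pi_0M(T')\to\pi_0M(T)\bigr).
\]

\begin{prop}\label{prop_zeros}
The ideal $I(T'/T)$ vanishes at $(\xi,t)$ if and only if every orbit of
$G_\xi\cap G_t$ on $q^{-1}(t)$ has size divisible by $p$. If this happens at no
point, then $q_!$ is surjective on $\pi_0$.
\end{prop}

\begin{proof}
Let $O_1,\dots,O_m$ be the orbits, and choose $t_i\in O_i$. Then
\[
(q_!a)(\xi,t)=\sum_i|O_i|\,a(\xi,t_i).
\]
The pairs $(\xi,t_i)$ lie in distinct $G$-orbits. By Proposition
\ref{prop_enough}(1), the ring maps $a\mapsto a(\xi,t_i)$ are distinct, and so
they are linearly independent over $L$. This proves the first statement. The
second follows from Proposition \ref{prop_enough}(2).
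\end{proof}

\section{The splitting criterion}

Fix $\Omega=G/H_1\sqcup\dots\sqcup G/H_r$, and an integer $c$ with
$c\geq v_p(|H_i|)$ for all $i$.

\subsection{Stabilization}

The ideals $I(\Omega_l/\Omega_j)$ decrease with $l$. The key point is that the
ideals themselves stabilize, and not only their radicals.

\begin{prop}\label{prop_stable}
For $j\geq2$ and $l\geq j+c$ we have
$I(\Omega_l/\Omega_j)=I(\Omega_{j+c}/\Omega_j)$.
\end{prop}

\begin{proof}
Let $T=\Omega_{j+c}\times_{\Omega_j}\Omega_l$. We claim that the transfer along
$T\to\Omega_{j+c}$ is surjective. Take $\xi\in\Pt(M)$ and $t\in\Omega_{j+c}$, and
choose $\omega\in\Omega$ above $t$. The finite group $F=G_\xi\cap G_t$ is
contained in $N_{j+c}G_\omega$. By Lemma \ref{lem_rigid}, it fixes $b^{-1}\omega$
for some $b\in N_j$. The points $\omega$ and $b^{-1}\omega$ have the same image in
$\Omega_j$. So $t$ and the image of $b^{-1}\omega$ in $\Omega_l$ define an
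$F$-fixed point of $T$ above $t$, and the claim follows from Proposition
\ref{prop_zeros}.

Since transfers compose, we conclude that
\[
I(\Omega_{j+c}/\Omega_j)=I(T/\Omega_j)\subset I(\Omega_l/\Omega_j)\subset
I(\Omega_{j+c}/\Omega_j).\qedhere
\]
\end{proof}

Write $J_j=I(\Omega_{j+c}/\Omega_j)$ for the stable ideal.

\begin{cor}\label{cor_extend}
If $a\in J_2$, then the corresponding map $E(\Omega_2)\to M$ extends over
$E(\Omega)$.
\end{cor}

\begin{proof}
The transfer along $\Omega_{j+1}\to\Omega_j$ carries $J_{j+1}$ onto
$I(\Omega_{j+1+c}/\Omega_j)=J_j$. Starting from $a_2=a$, we can therefore choose
$a_j\in J_j$ so that $a_{j+1}$ transfers to $a_j$. By duality these are maps
$E(\Omega_j)\to M$ which are compatible up to homotopy. They extend over the
sequential colimit \eqref{eq_colim}.
\end{proof}

\subsection{Sections and unital maps}

\begin{thm}\label{thm_section}
A homotopy ring map $f\colon M\to E(\Omega)$ has a section if and only if
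$f_*\colon A\to C(\Omega,\kappa)$ is surjective.
\end{thm}

\begin{proof}
Necessity is clear, so suppose that $f_*$ is surjective. It induces an
equivariant injection $f^*\colon\Pt(E(\Omega))\to\Pt(M)$. Consider the ring map
\[
\pi_0M(\Omega_2)\to Z:=C(\Omega\times\Omega_2,\kappa)^G,\qquad
a\mapsto f_*\circ\bar a.
\]
The group $G$ has finitely many orbits on $\Omega\times\Omega_2$, so $Z$ is a
finite product of finite fields. By Lemma \ref{lem_noether}, the ring maps
$Z\to L$ are the $G$-orbits of $\Pt(E(\Omega))\times\Omega_2$. These remain
distinct in $\Pt(M)\times\Omega_2$, so by Proposition \ref{prop_enough} the image
of $\pi_0M(\Omega_2)$ separates them. The dimension of a finite reduced
$\F_p$-algebra is the number of its maps to $L$. Hence the image is all of $Z$.

Let $\epsilon\in Z$ be the characteristic function of the graph of the
projection $\Omega\to\Omega_2$. A point of $Z$ at which $\epsilon=1$ has the form
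$(\eta,t)$, where $\eta$ is evaluation at some $\omega\in\Omega$ followed by an
embedding $\kappa\to L$, and $t$ is the image of $\omega$. Since $f^*$ is
injective, $G_{f^*\eta}=G_\eta\subset G_\omega$. This group fixes the image of
$\omega$ in $\Omega_{2+c}$, so by Proposition \ref{prop_zeros} the ideal $J_2$
does not vanish at $(f^*\eta,t)$. The image of $J_2$ is thus an ideal of $Z$
which vanishes nowhere on the support of $\epsilon$, and so contains $\epsilon$.

Choose $a\in J_2$ mapping to $\epsilon$, and extend it to $s\colon E(\Omega)\to M$
by Corollary \ref{cor_extend}. The composite $fs$ induces a $\kappa$-linear,
$G$-equivariant endomorphism $\phi$ of $C(\Omega,\kappa)$. By the choice of $a$
and property (3) of Section \ref{sec_galois}, $\phi$ is the identity on
$\Map(\Omega_2,\kappa)=C(\Omega,\kappa)^{N_2}$. A nonzero discrete representation
of a pro-$p$ group in characteristic $p$ has a nonzero invariant vector, so
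$\ker\phi=0$. Moreover, $\phi$ preserves the finite-dimensional subspaces
$C(\Omega,\kappa)^{N_j}$, which exhaust $C(\Omega,\kappa)$. So $\phi$ is
bijective. Hence $fs$ is an equivalence, and $s(fs)^{-1}$ is a section of $f$.
\end{proof}

\begin{thm}\label{thm_unital}
There is a unital map $E(\Omega)\to M$ if and only if, for every $\xi\in\Pt(M)$, a
Sylow $p$-subgroup of $G_\xi$ fixes a point of $\Omega$.
\end{thm}

\begin{proof}
The map corresponding to $a\in\pi_0M(\Omega_j)$ is unital exactly when $a$
transfers to $1\in\pi_0M$. By Proposition \ref{prop_zeros}, such a class exists
exactly when every $G_\xi$ has an orbit of size prime to $p$ on $\Omega_j$. This
says that a Sylow $p$-subgroup of $G_\xi$ fixes a point of $\Omega_j$.

If there is a unital map from $E(\Omega)$, then this holds for all $j$, and
compactness gives a fixed point in $\Omega$. Conversely, if there are fixed
points in $\Omega$, choose $a'\in\pi_0M(\Omega_{2+c})$ which transfers to $1$.
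Its transfer to $\pi_0M(\Omega_2)$ lies in $J_2$ and defines a unital map, which
extends by Corollary \ref{cor_extend}.
\end{proof}

\section{The sharp construction and the string orientation}

In this section we check the hypotheses of the last two theorems for bordism
spectra. To have evenness for all $k$, we borrow from Hovey--Ravenel \cite{hr}
the device of replacing $\BU\cov{2k}$ by a Wilson space.

\begin{defn}
For $k\geq1$, let $\MW_k$ be the Thom spectrum of the infinite loop map
\[
\Omega^\infty\Sigma^{2k}\MU\to\Omega^\infty\Sigma^{2k}\ku=\BU\cov{2k}\to\BU
\]
induced by the Todd orientation.
\end{defn}

This is an $\EE_\infty$-ring with a ring map to $\MU\cov{2k}$. By Wilson's theorem
\cite{wilson}, $\Omega^\infty\Sigma^{2k}\MU$ has torsion free homology
concentrated in even degrees. So $K(n)_*\MW_k$ is even.

\begin{construction}\label{constr_theta}
Let $\mathcal L_1,\dots,\mathcal L_k$ be the tautological bundles on
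$(\CP^\infty)^k$. The product of their $\MU$-Euler classes lifts the virtual
bundle $V_k=\prod_i(1-\mathcal L_i)$ to $\Omega^\infty\Sigma^{2k}\MU$. So $V_k$
has an $\MW_k$-Thom class. It also has an $E$-Thom class, determined by a
coordinate $x\in E^0\CP^\infty$ lifting that of $\Gamma$. The ratio of the first
to the second is a unit
\[
\theta\in E_0\MW_k[[x_1,\dots,x_k]]^\times.
\]
For $\xi\in\Pt(\MW_k)$, let $\theta_\xi\in L[[x_1,\dots,x_k]]^\times$ be its
image. For a nonempty subset $I\subset\{1,\dots,k\}$, let $x_I$ be the formal sum
of the $x_i$ with $i\in I$. We put
\[
s_\xi=\theta_\xi\cdot\prod_{I\neq\emptyset}x_I^{(-1)^{|I|}}.
\]
In the language of \cite{ahs}, this is the $\Theta^k$-structure at $\xi$, written
as a meromorphic function on $\Gamma^k$.
\end{construction}

\subsection{Bordism spectra are almost free}

For $\MU\cov{6}$ and $\MString$ at $n=p=2$, a property of the following kind
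underlies \cite{tokic}.

\begin{prop}\label{prop_almost_free}
At every height and prime, $N_k$ acts freely on $\Pt(\MW_k)$. In particular
$\MW_k$ is almost free.
\end{prop}

\begin{proof}
Suppose that a nontrivial element of $N_k$ fixes $\xi$. Modulo $\m$, it carries
the coordinate $x$ to an automorphism $g(x)$ of $\Gamma$ which differs from the
identity by a nonzero endomorphism divisible by $p^k$. Thus
\[
g(x)\equiv x+ax^q\pmod{x^{q+1}},
\]
where $a\in\kappa^\times$ and $q\geq p^k$ is a power of $p$. The element fixes the
$\MW_k$-Thom class of $V_k$. Modulo $\m$, it multiplies the $E$-Thom class by
$\prod_I(g(x_I)/x_I)^{(-1)^{|I|}}$. As it also fixes $\xi$, we obtain
\[
\theta_\xi\bigl(g(x_1),\dots,g(x_k)\bigr)\cdot
\prod_{I\neq\emptyset}\Bigl(\frac{g(x_I)}{x_I}\Bigr)^{(-1)^{|I|}}
=\theta_\xi(x_1,\dots,x_k).
\]
The two occurrences of $\theta_\xi$ are units which agree in degrees less than
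$q$. Cancelling them and taking the part of degree $q-1$ gives
\[
a\sum_{I\neq\emptyset}(-1)^{|I|}\Bigl(\sum_{i\in I}x_i\Bigr)^{q-1}=0.
\]
Consider the monomial $x_1^{q-p^{k-1}}\prod_{i=2}^kx_i^{(p-1)p^{i-2}}$, of degree
$q-1$. It involves every variable, so it occurs only in the summand
$I=\{1,\dots,k\}$. Its coefficient in $(x_1+\dots+x_k)^{q-1}$ is $1$ by Lucas's
theorem. Hence $a=0$, a contradiction.
\end{proof}

\subsection{Recovering the elliptic curve}

Now let $n=2$ and $k\geq3$, and consider the ring map
\[
f\colon\MW_k\to\MU\cov{2k}\to\MU\cov{6}\to\MString\xrightarrow{\sigma}\tmf.
\]
On elliptic spectra, the orientation of \cite{ahr} restricts to the
$\MU\cov{6}$-orientation of Ando--Hopkins--Strickland \cite{ahs}, which is the
one given by the theorem of the cube. This has the following meaning. Let
$\eta=(\iota,C,\varphi)\in\Pt(\tmf)$. When $k=3$, the series $s_{f^*\eta}$ is the
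expansion along $\varphi$ of a rational function on $C^k$ with divisor
\begin{equation}\label{eq_divisor}
\sum_{I\neq\emptyset}(-1)^{|I|}\Bigl[\,\sum_{i\in I}P_i=0\,\Bigr].
\end{equation}
The same then holds for all $k\geq3$. Indeed, the identity
\[
(1-\mathcal L_1)(1-\mathcal L_2)=(1-\mathcal L_1)+(1-\mathcal L_2)
-(1-\mathcal L_1\mathcal L_2)
\]
writes $V_k$ as a signed sum of three pullbacks of $V_{k-1}$. Lifts of these
bundles to $\BU\cov{6}$ are unique, since $(\CP^\infty)^k$ has even cells. So the
function for $k$ is the corresponding product of pullbacks of the function for
$k-1$, and this has divisor \eqref{eq_divisor}.

Applying the sharp construction $k-1$ times amounts to regarding $s_{f^*\eta}$ as
a function of $x_1$ with Laurent parameters $x_2,\dots,x_k$. We show that its
coefficients remember the whole curve.

\begin{lem}\label{lem_field}
Use $\varphi$ to regard the function field $\mathcal K=L(C)$ as a subfield of
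$L((x_1))$. Expand $s=s_{f^*\eta}$ in $L((x_1))((x_2))\cdots((x_k))$. Then the
coefficients of the monomials in $x_2,\dots,x_k$ generate $\mathcal K$ as a field
over $L$.
\end{lem}

\begin{proof}
For a field $\mathcal F$, write $\mathcal F^\sharp=\mathcal F((x_2))\cdots((x_k))$.
Since $s$ is a rational function on $C^k$, it lies in the compositum
$\mathcal KL^\sharp\subset\mathcal K^\sharp$, which is the function field of $C$
over $L^\sharp$. So the coefficients generate a subfield
$\mathcal K'\subset\mathcal K$.

By \eqref{eq_divisor}, the divisor of $s$ on $C_{L^\sharp}$ is
\[
-\sum_{J\subset\{2,\dots,k\}}(-1)^{|J|}\Bigl[-\sum_{j\in J}P_j\Bigr],
\]
where $P_2,\dots,P_k\in C(L^\sharp)$ are independent generic points. Its part
supported on $C(L)$ is exactly $-[0]$. In particular $s\notin L^\sharp$, so
$\mathcal K'\neq L$. Therefore $\mathcal K'\subset\mathcal K$ corresponds to a
finite map $\pi\colon C\to C'$ of smooth projective curves over $L$. Let $d$ be
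its degree.

Choose a basis $1=e_1,\dots,e_d$ of $\mathcal K$ over $\mathcal K'$. It spans
$\mathcal KL^\sharp$ over $\mathcal K'L^\sharp$, and it is linearly independent
over $(\mathcal K')^\sharp$. Since $s$ lies in both $\mathcal KL^\sharp$ and
$(\mathcal K')^\sharp$, it lies in $\mathcal K'L^\sharp$. Hence the divisor of $s$
is a pullback along $\pi$. A closed point of $C_{L^\sharp}$ comes from $C(L)$ if
and only if its image comes from $C'(L)$. So $-[0]$ is itself a pullback, and
comparing degrees gives $d=1$.
\end{proof}

\begin{prop}\label{prop_surjective}
For $k\geq3$, the map $f_*\colon K_0\MW_k\to K_0\tmf$ is surjective.
\end{prop}

\begin{proof}
The image is a $\kappa$-subalgebra of $C(\Omega_{\mathrm{ell}},\kappa)$, so it is
enough to show that it separates points. Suppose that $(\iota,C,\varphi)$ and
$(\iota',C',\varphi')$ have the same image $\xi\in\Pt(\MW_k)$. Then
$\iota=\xi|_\kappa=\iota'$. By Lemma \ref{lem_field}, applied to $s_\xi$, the
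subfields $L(C)$ and $L(C')$ of $L((x_1))$ coincide. This gives an isomorphism of
curves $C\simeq C'$ which carries $\varphi$ to $\varphi'$. It preserves the
origin, and so is an isomorphism of elliptic curves. By (T2) the two points are
equal.
\end{proof}

\subsection{The splittings}

\begin{thm}\label{thm_split}
For $k\geq3$ and $m\geq8$, the maps $\MU\cov{2k}\to\tmf$ and $\MO\cov{m}\to\tmf$
have $K(2)$-local sections.
\end{thm}

\begin{proof}
By (T1) and Propositions \ref{prop_almost_free} and \ref{prop_surjective},
Theorem \ref{thm_section} applies to $f\colon\MW_k\to\tmf$. So $f$ has a section.
It factors through $\MU\cov{2k}$, and through $\MO\cov{m}$ once $2k\geq m$.
\end{proof}

\begin{thm}\label{thm_retract}
Let $M$ be $\MU\cov{2k}$ or $\MO\cov{m}$, with $k,m\geq1$. Let $R$ be either
$\tmf$, with $n=2$, or $E^{hH}$, where $H\subset G$ is a finite subgroup containing
a finite $p$-subgroup of $\OD^\times$ of maximal order. Then $K(n)$-locally there
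is a unital map $R\to M$, and the unit map $M\to R\otimes M$ has a retraction.
\end{thm}

\begin{proof}
In either case $R=E(\Omega)$, and every finite $p$-subgroup of $\OD^\times$ fixes a
point of $\Omega$ (Lemma \ref{lem_sylow} and Section \ref{sec_tmf}). By
Proposition \ref{prop_almost_free} and Theorem \ref{thm_unital} there is a unital
map $R\to\MW_l$ for every $l$. For large $l$ we compose with $\MW_l\to M$. The
retraction is $R\otimes M\to M\otimes M\to M$.
\end{proof}

The first statement of Theorem \ref{B} follows from the Thom isomorphism
$\tmf\wedge\MString\simeq\tmf\wedge\mathrm{BString}_+$.

\begin{cor}\label{cor_hurewicz}
For every $K(2)$-local spectrum $X$ and every $m\geq8$, the Hurewicz maps from
$\pi_*X$ to $\pi_*(\MO\cov{m}\otimes X)$ and to $\pi_*(\tmf\otimes X)$ have the same
kernel.
\end{cor}

\begin{proof}
There are unital maps in both directions between $\tmf$ and $\MO\cov{m}$.
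\end{proof}

In the last corollary nothing is $K(2)$-localized.

\begin{cor}\label{cor_manifolds}
Let $X$ be a finite $p$-local spectrum of type $2$. Then
$\MU\cov{6}_*(X)\to\tmf_*(X)$ has finite cokernel, and hence so does
$\MString_*(X)\to\tmf_*(X)$.
\end{cor}

\begin{proof}
Let $v$ be a $v_2$-self map of $X$. The map $v^{-1}X\to L_2X$ is a
$\BP$-equivalence, and $L_2$ is smashing \cite[\S7.5]{ravenel}. The spectrum
$\MU\cov{6}_{(p)}$ has the Bousfield class of $\BP$ \cite{hr}. So for every
$\MU\cov{6}$-module $Y$,
\[
Y\wedge v^{-1}X\simeq Y\wedge L_2X\simeq L_{K(2)}Y\wedge X.
\]
We apply this to $\MU\cov{6}$ and to $\tmf$. By Theorem \ref{thm_split}, the
cokernel is $v$-power torsion. On the other hand, the $\tmf$-homology of a finite
spectrum of type $3$ is a finite group, that is, $\tmf$ has fp-type $2$
(\cite{mr}, \cite{mathewtmf}). Applying this to $X/v$ shows that $\tmf_*(X)$ is
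finitely generated over $\Z/p^a[v]$ for some $a$. So the cokernel is finite.
\end{proof}

\section{Further directions}

The conjectured splitting at $2$ would make Corollary \ref{cor_manifolds} true for
all finite $2$-local spectra, with zero cokernel. The following intermediate
statement may be more accessible.

\begin{ques}
Does $\MString_*(X)\to\tmf_*(X)$ have finite cokernel for every finite $2$-local
spectrum $X$?
\end{ques}

Our section takes values in the completion $L_{K(2)}\MString$. To use it here one
would need control of the $v_1$-power torsion in $\MString_*(X)$, which we do not
have.

Anderson--Brown--Peterson identify all the summands of spin bordism. Theorem
\ref{B} exhibits $K(2)$-local string bordism as a retract of a $\tmf$-module, but
it does not describe that retract.

\begin{ques}
Is $L_{K(2)}\MString$ equivalent to a sum of finite $L_{K(2)}\tmf$-modules? If so,
which modules occur?
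\end{ques}

Finally, Lemma \ref{lem_field} uses only the effect of the sharp construction on
Thom classes, while \cite{cl} provides it as an operation on $\EE_\infty$-ring
maps.

\begin{ques}
Can the $\EE_\infty$ Jacobi orientation $\mathrm{MSU}\to\tmf^{t\mathbb T}$ of
\cite{cl} be used to compare the section constructed here with the splittings at
height one?
\end{ques}

\end{document}
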